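\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Lap}{\mathcal L}
\newcommand{\LJac}{L_{\mathrm{Jac}}}
\newcommand{\Sing}{\mathcal S}
\newcommand{\tI}{\widetilde I}
\newcommand{\tg}{\widetilde\gamma}
\newcommand{\tP}{\widetilde P}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2em}

\title[Symmetric Gaussian isoperimetry in all dimensions]
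{The symmetric Gaussian isoperimetric problem in all dimensions:
slabs, convexity and dimension reduction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the symmetric Gaussian isoperimetric conjecture in every dimension
for all volumes outside $(1/4,3/4)$: the only minimizers of Gaussian perimeter
among centrally symmetric sets of such a volume are symmetric slabs or their
complements. For every volume $v>1/2$ we show that the minimal perimeter is
independent of the dimension from an explicit dimension on, and that all
minimizers are then cylinders over smooth convex bodies of dimension at most
$\max\{1,\frac52\Phi^{-1}(v)^{-2}\}$. In the middle range of volumes we
determine the dimension-free minimal perimeter to within $9\%$. The main device
is an auxiliary Gaussian variable of variance $1/2$, which forces minimizers to
be convex and is then removed by a third-order deformation.
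\end{abstract}
\maketitle

\section{Introduction}

Write $\gamma_n$ for the standard Gaussian measure on $\R^n$ and $\rho_n$ for
its density. The \emph{Gaussian perimeter} of a set $E\subset\R^n$ with reduced
boundary $\partial^*E$ is
\[
 P_{\gamma_n}(E)=\int_{\partial^*E}\rho_n\dd\mathcal H^{n-1},
\]
and is $+\infty$ if $E$ does not have locally finite perimeter. Sets which
differ by a null set are identified. Let $\varphi=\rho_1$, let $\Phi$ be its
distribution function, and put $I_\gamma=\varphi\circ\Phi^{-1}$. The Gaussian
isoperimetric inequality reads $P_{\gamma_n}(E)\ge I_\gamma(\gamma_n(E))$, with
equality for half-spaces. We are concerned with centrally symmetric sets, and
thus with the profiles
\[
 I_n(v)=\inf\{P_{\gamma_n}(E):E=-E,\ \gamma_n(E)=v\},\qquad
 I_\infty(v)=\inf_nI_n(v).
\]
They satisfy $I_{n+1}\le I_n$ and $I_n(1-v)=I_n(v)$. The problem of finding the
minimizers goes back to Barthe \cite{Barthe}; see also \cite{ODonnell}. The
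expected answer was formulated by Heilman \cite[Conjecture~1.3]{Heilman}.

\begin{conjecture}[Symmetric Gaussian isoperimetric conjecture]\label{conj}
For $n\ge1$ and $v\in(0,1)$, every minimizer for $I_n(v)$ is, up to rotation, a
round cylinder $B_r^k\times\R^{n-k}$ with $1\le k\le n$, or the complement of
one.
\end{conjecture}

Milman \cite[Theorem~1.2]{Milman} recently proved the conjecture for $n=2$,
using structural results of Barchiesi, Cagnetti and Julin \cite{BCJ}. Much less
is known for $n\ge3$. Barchiesi and Julin \cite{BJ} showed that slabs ($k=1$)
are the unique minimizers when $v$ is sufficiently close to $1$, uniformly in
$n$. La Manna \cite{LaManna} proved that $B_r^n$ is a local minimizer for
$r^2<n+1$ and is unstable for $r^2>n+1$. Heilman \cite{Heilman} classified
convex minimizers under conditions on their average curvature. He also proved
\cite{Heilman2} that a minimizer which splits off a line is convex or has
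convex complement, but it was not known that minimizers in high dimension do
split. A conjecture of Morgan, recorded in \cite{Heilman}, predicts that for
$v\ne1/2$ the sequence $I_n(v)$ is eventually constant.

\medskip
Our first result confirms the conjecture in all dimensions for half of all
volumes.

\begin{theorem}[Confirmation outside the middle volumes]\label{thm:main}
Conjecture~\ref{conj} holds for every $n\ge1$ and every
$v\in(0,\frac14]\cup[\frac34,1)$. More precisely, for $v\ge\frac34$ the
minimizers are exactly the slabs $\{|\ip x\theta|<r\}$ of volume $v$, and for
$v\le\frac14$ they are the complements of slabs.
\end{theorem}

In the statement about slabs, $3/4$ cannot be lowered to $7/10$. At that volume
the planar disk has perimeter $0.4655\ldots$ and the slab has perimeter
$0.4663\ldots$. The second result applies to all volumes other than $1/2$, and
proves the stabilization predicted by Morgan.

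\begin{theorem}[Convexity and dimension reduction]\label{thm:main2}
Let $v\in(\frac12,1)$ and
$k_v=\max\{1,\lfloor\frac52\Phi^{-1}(v)^{-2}\rfloor\}$. For every $n\ge k_v$ we
have $I_n(v)=I_\infty(v)$, and every minimizer is a rotation of
$K\times\R^{n-k}$, where $k\le k_v$ and $K\subset\R^k$ is a bounded symmetric
convex set with smooth boundary.
\end{theorem}

\begin{theorem}[The middle volumes]\label{thm:main3}
For all $n\ge1$ and $v\in[\frac14,\frac34]$ we have
$I_n(v)\ge1.295\,I_\gamma(v)$.
\end{theorem}

High-dimensional balls show that $I_\infty\le\sqrt2\,I_\gamma$, so
Theorem~\ref{thm:main3} determines $I_\infty$ to within $9\%$. We do not prove
the full conjecture. For $n\ge3$ and $\frac14<v<\frac34$ it remains open. When
$v>\frac12$ and $n\ge k_v$, what is missing is precisely that the body $K$ in
Theorem~\ref{thm:main2} is a ball.

Viana \cite{Viana} has published a classification for the analogous problem on
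the sphere. Theorems~\ref{thm:main}--\ref{thm:main3} do not use it.
Section~\ref{sec:conditional} explains why, and shows what follows when it is
combined with our results.

\medskip
The proof has three ingredients. First, we adjoin a Gaussian variable $z$ of
variance $1/2$, on which no symmetry is imposed. It models the radial variable
of a space of very high dimension. By Ehrhard's symmetrization a second such
variable is of no further use, so every minimizer of the extended problem
remains minimizing after multiplication by a line. An adaptation of the
argument of Heilman \cite{Heilman2}, itself based on Colding--Minicozzi
\cite{CM}, then gives convexity. Second, if a minimizer depends on $z$, one
more coordinate lowers its perimeter by an amount independent of $n$. This can
happen only finitely often, so in high dimension the auxiliary variable
disappears. Third, we study the resulting convex body $K\subset\R^k$. Linear
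deformations, which were used in the plane in \cite{Milman}, bound $k$ in terms
of the Lagrange multiplier. The Key Inequality of Proposition~\ref{prop:key}
shows that the multiplier is large when $v\ge3/4$. Together these give $k\le2$,
and Milman's theorem applies.

Section~\ref{sec:extended} introduces the extended problem, and
Section~\ref{sec:convex} proves that its minimizers are convex.
Section~\ref{sec:remove} removes the auxiliary variable.
Section~\ref{sec:rank} bounds $k$, and Section~\ref{sec:key} proves the Key
Inequality. The theorems are deduced in Section~\ref{sec:proofs}. The appendix
contains the standard regularity facts and the curvature identities.

\section{The extended problem}\label{sec:extended}

For $d\in\{1,2\}$ equip $\R^n\times\R^d$ with the probability measure $\tg$ of
density $\rho_n(x)\pi^{-d/2}e^{-|z|^2}$, and let $\tP$ be the perimeter weighted
by this density. A set or function is \emph{even} if it is invariant under
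$(x,z)\mapsto(-x,z)$. A set $E\subset\R^n\times\R$ is \emph{monotone} if
$\mathbf1_E$ is nonincreasing in $z$. Define
\[
 \tI_n(v)=\inf\{\tP(E):E\subset\R^n\times\R\text{ even and monotone},\
 \tg(E)=v\}.
\]
Compactness in $BV_{\rm loc}$ shows that the infimum is attained and that
$\tI_n$ is lower semicontinuous. We call the optimal sets \emph{extended
minimizers}. Cylinders and the half-spaces $\{z<c\}$ are admissible, and we may
take complements and reverse $z$. Hence
\begin{equation}\label{eq:basic}
 \tI_{n+1}\le\tI_n\le\min\{I_n,\sqrt2\,I_\gamma\}<1,\qquad
 \tI_n(1-v)=\tI_n(v).
\end{equation}

The next lemma is Ehrhard's symmetrization \cite{Ehrhard}. We give the short
proof by Bobkov's inequality, in the manner of \cite{BartheMaurey}.

\begin{lemma}[Symmetrization]\label{lem:sym}
If $d\in\{1,2\}$ and $F\subset\R^n\times\R^d$ is even, then
$\tP(F)\ge\tI_n(\tg(F))$.
\end{lemma}

\begin{proof}
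Let $v=\tg(F)\in(0,1)$, and let $f_s$ be the image of $\mathbf1_F$ at time $s>0$
under the Ornstein--Uhlenbeck semigroup of $\tg$. It is smooth and even, takes
values in $(0,1)$, has mean $v$, and satisfies
$\int|\nabla f_s|\dd\tg\le\tP(F)$. Let $u(x)$ be the mean of $f_s(x,\cdot)$.
Bobkov's inequality \cite{Bobkov}, rescaled to variance $1/2$, bounds
$\sqrt2I_\gamma(u(x))$ by the mean over $z$ of
$(2I_\gamma(f_s)^2+|\nabla_zf_s|^2)^{1/2}$. By the triangle inequality,
\[
 \int\sqrt{2I_\gamma(u)^2+|\nabla u|^2}\dd\gamma_n
 \le\int\sqrt{2I_\gamma(f_s)^2+|\nabla f_s|^2}\dd\tg
 \le\tP(F)+\sqrt2\int I_\gamma(f_s)\dd\tg.
\]
The left side is the perimeter of the even monotone set
$\{\sqrt2z<\Phi^{-1}(u(x))\}$, whose measure is $v$. The last integral tends to
zero as $s\to0$.
\end{proof}

Until the end of Section~\ref{sec:remove} we assume $n\ge8$. Write $X=(x,z)$ and
$D=\operatorname{diag}(1,\ldots,1,2)$. On a hypersurface with outer unit normal
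$N$, let $A=\nabla N$ be the second fundamental form, $H=\operatorname{tr}A$, and
$\mu$ the weighted area measure. Integrals over hypersurfaces are taken with
respect to $\mu$ unless stated otherwise. The weighted Laplacian, the Jacobi
operator and the index form are
\[
 \Lap f=\Delta f-\ip{DX}{\nabla f},\qquad
 \LJac=\Lap+|A|^2+\ip{DN}N,
\]
\[
 \Q(f)=\int|\nabla f|^2-\bigl(|A|^2+\ip{DN}N\bigr)f^2.
\]
We represent a set by the open set of points near which it has full measure.
The following standard facts are justified in the appendix.

\begin{lemma}[Regularity and variations]\label{lem:reg}
Let $E$ be an extended minimizer.
\begin{enumerate}
\item $\partial E$ is the disjoint union of a smooth even hypersurface $\Sigma$,
with $E$ on one side of it, and a closed set $\Sing$ with
$\mathcal H^{n-6}(\Sing)=0$.
\item There is $a\in\R$ such that
\begin{equation}\label{eq:stat}
 H=\ip{DX}N-a\quad\text{on }\Sigma.
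\end{equation}
Moreover $\Q(f)\ge0$ for every even Lipschitz $f$ with compact support in
$\Sigma$ and $\int f=0$.
\item There are even Lipschitz functions $\eta_j:\Sigma\to[0,1]$ with compact
support such that $\eta_j\to1$ pointwise and $\int|\nabla\eta_j|^6\to0$.
\end{enumerate}
\end{lemma}

Let $D_T$ be the restriction of the bilinear form $D$ to the tangent space.
Equation \eqref{eq:stat} implies (see the appendix)
\begin{equation}\label{eq:identities}
 \Lap X=-DX+aN,\qquad \LJac N=DN,\qquad \LJac A=AD_T+D_TA-aA^2.
\end{equation}

\begin{lemma}[Concavity]\label{lem:concave}
The function $\tI_n$ is concave on $(0,1)$. An extended minimizer of measure
$v>\frac12$ and perimeter $P$ satisfies
\begin{equation}\label{eq:abounds}
 v-\tfrac12\le a\le\frac P{1-v}.
\end{equation}
\end{lemma}

\begin{proof}
Deform an extended minimizer of any measure $v$ with normal velocity $f$, a
smooth even approximation of $\eta_j$. By Lemma~\ref{lem:sym}, the perimeter of
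the deformed set, as a function of its measure, touches $\tI_n$ from above at
$v$. Its first derivative there is $-a$, and its second derivative is
\[
 \frac{\Q(f)}{(\int f)^2}\le\frac{\int|\nabla f|^2-\int f^2}{(\int f)^2}.
\]
The right side can be made arbitrarily close to $-1/P<-1$. Put
$g(v)=\tI_n(v)+\frac12(v-\frac12)^2$. Then $g$ minus an affine function has no
interior local minimum. Since $g$ is lower semicontinuous, it is concave, and so
is $\tI_n$. As $g$ is symmetric about $\frac12$, its supergradient
$-a+v-\frac12$ is nonpositive for $v>\frac12$. Finally $-a$ is a supergradient
of the nonnegative function $\tI_n$, so $P-a(1-v)\ge0$.
\end{proof}

The auxiliary variable was introduced for the sake of the following bound, in
which $f$ need not have mean zero.

\begin{lemma}[Spectral bound]\label{lem:spectral}
On an extended minimizer, $\Q(f)+2\int f^2\ge0$ for every even Lipschitz $f$
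with compact support in $\Sigma$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:sym} with $d=2$, the set $E\times\R$ is minimizing among even
subsets of $\R^n\times\R^2$. Let $z'$ be the new coordinate and let $\chi(z')$
be smooth, odd and compactly supported. The function $f\chi$ is even in our
sense and has mean zero. Stability of $E\times\R$ gives
\[
 \Q(f)\int\chi^2e^{-z'^2}\dd z'+\int f^2\int(\chi')^2e^{-z'^2}\dd z'\ge0.
\]
Let $\chi$ approximate $z'$, which has variance $1/2$.
\end{proof}

\section{Convexity of the extended minimizers}\label{sec:convex}

\begin{proposition}\label{prop:convex}
An extended minimizer $E$ of measure $v>\frac12$ is convex, and its whole
boundary is smooth.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:concave} we have $a>0$.

\medskip\noindent\emph{Step 1. The curvature is nonnegative on $\Sigma$.}
Let $\kappa$ be the smallest principal curvature and $u=\max\{-\kappa,0\}$. This
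function is even and locally semiconvex. At a point where $u>0$, take a unit
eigenvector $\xi$ for $\kappa$ and extend it by parallel transport along
geodesics. Then $-A(\xi,\xi)$ touches $u$ from below. At that point
\eqref{eq:identities} gives
\[
 \LJac\bigl(-A(\xi,\xi)\bigr)=2u\ip{D\xi}\xi+au^2\ge2u+au^2.
\]
By semiconvexity, $\LJac u\ge2u+au^2$ holds on $\Sigma$ in the sense of
distributions. Test this inequality with $u\eta^2$, where $\eta=\eta_j^3$, and
apply Lemma~\ref{lem:spectral} to $u\eta$:
\[
 0\le\Q(u\eta)+2\int u^2\eta^2\le-a\int u^3\eta^2+\int u^2|\nabla\eta|^2.
\]
H\"older's inequality now gives
\[
 a\int u^3\eta_j^6\le9\int u^2\eta_j^4|\nabla\eta_j|^2
 \le9\Bigl(\int u^3\eta_j^6\Bigr)^{2/3}\Bigl(\int|\nabla\eta_j|^6\Bigr)^{1/3}.
\]
Hence $\int u^3\eta_j^6\to0$, and $u\equiv0$.

\medskip\noindent\emph{Step 2. Each component $C$ of $E$ is convex and smooth.}
Since $\mathcal H^{n-1}(\Sing)=0$, almost every affine two-plane in $\R^{n+1}$
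misses $\Sing$ and is transversal to $\Sigma$. The section of $E$ by such a plane
is a smooth, locally convex open set, so its components are convex. Thus, for a
generic triple of points, $[X_0,X_1]\cup[X_1,X_2]\subset C$ implies
$[X_0,X_2]\subset C$. Join two points of $C$ by a polygonal path, perturb the
vertices so that all triples are generic, and use induction on the number of
edges. It follows that a dense set of pairs in $C\times C$ are joined by
segments in $C$, so $\overline C$ is convex. Since $\partial E$ is null, our
choice of representative makes $C$ the interior of $\overline C$.

Locally $\partial C$ is therefore the graph of a Lipschitz function, which solves
\eqref{eq:stat} off a closed $\mathcal H^{n-1}$-null set. A cutoff argument shows
that it is a weak solution across this set. By the De Giorgi--Nash and Schauder
theories it is smooth.

On $\partial C$ we have $|A|\le H\le2|X|$, and area grows polynomially. We may
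therefore integrate by parts whenever the functions involved grow at most
exponentially.

\medskip\noindent\emph{Step 3. There is only one component.}
Integrate the first identity in \eqref{eq:identities} over $\partial C$. The
divergence theorem gives $\int_{\partial C}N=-\int_CDX\dd\tg$, and so
\[
 \int_{\partial C}X\dd\mu+a\int_CX\dd\tg=0.
\]
If $0\notin C$, some linear functional is positive on $C$, which contradicts
this identity. So every component contains the origin.
\end{proof}

From now on $\Sigma$ denotes the whole of $\partial E$. By approximation,
$\Q(f)\ge0$ for all smooth even $f$ of mean zero such that $f$ and $\nabla f$
grow polynomially.

\section{Removing the auxiliary variable}\label{sec:remove}

Fix $v\in(\frac12,1)$. In this section the positive constants $c,C$, and those
in the $O$-notation, depend on $v$ but not on $n$. Let $E$ be an extended
minimizer of measure $v$ and perimeter $P$. By \eqref{eq:basic} and
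\eqref{eq:abounds}, both $a$ and $P$ lie in $[c,C]$. Let $w$ be the
$z$-component of $N$. Since $E$ is monotone, $w\ge0$. By \eqref{eq:identities},
\begin{equation}\label{eq:zw}
 \Lap z=-2z+aw,\qquad\LJac w=2w,\qquad
 \Lap x_j=-x_j+aN_j,\qquad\LJac N_j=N_j
\end{equation}
for $1\le j\le n$.

\subsection{Vertical translations}
Put $e_s=e^{-2zs-s^2}$. Let $p(s)=\int e_s$ and $V(s)$ be the perimeter and the
measure of the translate of $E$ by $s$ in the $z$-direction. Then
$V'(s)=\int we_s$. Define
\[
 m(s)=\int w^2e_s,\qquad\ell(s)=p(s)+aV(s).
\]
Since $|\nabla z|^2=1-w^2$, integration by parts gives
$\int e_s\Lap z=2s\int e_s(1-w^2)$. Therefore
\begin{equation}\label{eq:ell}
 \ell'(s)=\int(\Lap z-2s)e_s=-2s\,m(s).
\end{equation}
In particular $\ell$ is maximal at $0$, and $p(s)\le P+a\le C$ for all $s$. The
derivatives of $e_s$ in $s$ are polynomials in $z+s$ multiplied by $e_s$, and
$e^{\mp2(z+s)}e_s=e\cdot e_{s\pm1}$. Bounding the polynomials by multiples of
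$e^{2(z+s)}+e^{-2(z+s)}$, we obtain
\begin{equation}\label{eq:uniform}
 \sup_s|V''(s)|+\sup_s|m''(s)|+|m(0)|+|m'(0)|+\int z^4\le C.
\end{equation}

\begin{lemma}\label{lem:w}
We have $m'(0)=-a\int w$. If $w\not\equiv0$, then $\int w\ge c$.
\end{lemma}

\begin{proof}
By \eqref{eq:zw}, $(\LJac-1)(x_jw)=aN_jw+2\ip{\nabla x_j}{\nabla w}$. This
function is orthogonal to $N_j$, because $(\LJac-1)N_j=0$. Sum over $j\le n$ and
use $\sum_jN_j\nabla x_j=-w\nabla z$:
\[
 a\int w(1-w^2)=\int\ip{\nabla z}{\nabla w^2}=\int w^2(2z-aw).
\]
Thus $a\int w=2\int zw^2=-m'(0)$.

Suppose that $\bar w=P^{-1}\int w>0$. The function $1-w/\bar w$ is even and has
mean zero. Using $\Q(1)\le-P$ and $\LJac w=2w$, stability gives
\[
 0\le\Q(1-w/\bar w)\le-P+4P-\frac2{\bar w^2}\int w^2.
\]
Hence $\int w^2\le C(\int w)^2$. Since $0\le w\le1$, H\"older's inequality and
\eqref{eq:uniform} yield
\[
 a\int w=2\int zw^2\le2\Bigl(\int z^4\Bigr)^{1/4}\Bigl(\int w^2\Bigr)^{3/4}
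 \le C\Bigl(\int w\Bigr)^{3/2}.
\]
This proves the lower bound.
\end{proof}

\subsection{A third-order deformation}

\begin{proposition}[Uniform gain]\label{prop:gain}
If some extended minimizer of measure $v$ in $\R^n\times\R$ has $w\not\equiv0$,
then $\tI_{n+1}(v)\le\tI_n(v)-c$.
\end{proposition}

\begin{proof}
Let $\zeta$ be a new standard Gaussian coordinate. For small $\varepsilon>0$ and
$\delta\in\R$, put
\[
 s(\zeta)=\varepsilon(1-\zeta^2)+\delta,\qquad
 F=\{(x,\zeta,z):(x,z-s(\zeta))\in E\}.
\]
The set $F\subset\R^{n+1}\times\R$ is even and monotone. Its measure is
\[
 \int V(s(\zeta))\dd\gamma_1=v+V'(0)\delta+O(\varepsilon^2+\delta^2).
\]
By Lemma~\ref{lem:w}, $V'(0)\ge c$. So for $\varepsilon\le c$ we can choose
$\delta=O(\varepsilon^2)$ with $\tg(F)=v$. Next,
\[
 \tP(F)=\int\Bigl(\int_\Sigma\sqrt{1+w^2s'^2}\;e_s\dd\mu\Bigr)\dd\gamma_1
 \le\int\bigl(p(s)+\tfrac12m(s)s'^2\bigr)\dd\gamma_1.
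\]
Write $m_0=m(0)$ and $m_1=m'(0)$. By \eqref{eq:ell} and \eqref{eq:uniform},
uniformly in $s\in\R$,
\[
 m(s)=m_0+m_1s+O(s^2),\qquad
 \ell(s)-\ell(0)=-m_0s^2-\tfrac23m_1s^3+O(s^4).
\]
Up to errors $O(\varepsilon^4)$, the Gaussian means of $s^2$, $s'^2$, $s^3$ and
$ss'^2$ are $2\varepsilon^2$, $4\varepsilon^2$, $-8\varepsilon^3$ and
$-8\varepsilon^3$. As $\tg(F)=v$, we obtain
\begin{align*}
 \tP(F)-P&\le\int\bigl(\ell(s)-\ell(0)+\tfrac12m(s)s'^2\bigr)\dd\gamma_1\\
 &=(-2+2)m_0\varepsilon^2+\bigl(\tfrac{16}3-4\bigr)m_1\varepsilon^3
 +O(\varepsilon^4).
\end{align*}
By Lemma~\ref{lem:w}, $m_1\le-c$. A small $\varepsilon$ depending only on $v$
completes the proof.
\end{proof}

\begin{proposition}\label{prop:structure}
Let $v\in(\frac12,1)$. For all sufficiently large $n$, every extended minimizer
of measure $v$ is independent of $z$, and $\tI_n(v)=I_n(v)=I_\infty(v)$.
In any dimension, a symmetric set with Gaussian volume $v$ and perimeter
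$I_\infty(v)$ is a rotation of a cylinder over a bounded symmetric convex set
$K\subset\R^k$ with smooth boundary. On $\partial K$,
\begin{equation}\label{eq:K}
 H=h-a,\qquad h:=\ip xN,
\end{equation}
for some $a>0$.
\end{proposition}

\begin{proof}
The sequence $\tI_n(v)$ is nonincreasing and nonnegative, so the conclusion of
Proposition~\ref{prop:gain} holds for only finitely many $n$. For all larger $n$,
every extended minimizer has $w\equiv0$ and is thus independent of $z$. Hence
$\tI_n(v)=I_n(v)$. By Proposition~\ref{prop:gain} alone this common value could
still decrease with $n$; we show in Lemma~\ref{lem:finish} below that it does
not. Granting this, let $E$ be a symmetric set of volume $v$ and perimeter
$I_\infty(v)$. Its product with a Euclidean space of large dimension and with the
$z$-axis is an extended minimizer. By Proposition~\ref{prop:convex} and
Lemma~\ref{lem:concave}, $E$ is convex and smooth, and satisfies \eqref{eq:K}
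with $a>0$. Finally, a symmetric convex set is the product of a subspace and a
bounded set.
\end{proof}

\section{Linear deformations and the rank bound}\label{sec:rank}

Let $K\subset\R^k$ be a bounded symmetric convex set with smooth boundary
satisfying \eqref{eq:K}. Denote by $\E$ the average over $\partial K$ with
respect to Gaussian area, and normalize the index form as
$\Q(f)=\E[|\nabla f|^2-(1+|A|^2)f^2]$. We call $K$ \emph{stable} if
$\Q(f)\ge0$ for all smooth even $f$ with $\E f=0$. This holds whenever $K$ is a
minimizer for $I_k$.

The functions $x_jN_i$ are the normal velocities of linear deformations. We sum
their index forms over $i$, a device used on the sphere in \cite{dCRR,Viana}.
The functions $N_iN_j$ play a similar role in \cite{Heilman}.

\begin{proposition}[Rank bound]\label{prop:rank}
If $K$ is stable, $k\ge2$ and $a>0$, then $a^2(k+1)\le4$.
\end{proposition}

Equality holds for the ball of radius $\sqrt{k+1}$.

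\begin{proof}
By the divergence theorem, the matrix $\E[x\otimes N]$ is a multiple of
$\int_K(\mathrm{Id}-x\otimes x)\dd\gamma_k$, and so is symmetric. Choose
coordinates in which it is diagonal. Put $M_j=\E[x_jN_j]$ and $G_j=\E N_j^2>0$.
Since $\Lap x_j=-x_j+aN_j$ and $\Lap N_j=-|A|^2N_j$, integration by parts gives
\begin{equation}\label{eq:moments}
 \E|\nabla x_j|^2=\E x_j^2-aM_j,\qquad
 \E[|A|^2x_jN_j]=\E\ip{\nabla x_j}{\nabla N_j}=M_j-aG_j.
\end{equation}
We have $\ip{\nabla x_j}{\nabla N_j}=A(\nabla x_j,\nabla x_j)\ge0$, so
$M_j\ge aG_j>0$.

The functions $x_jN_i-\delta_{ij}M_j$ are even and have mean zero. Using $|N|=1$
and \eqref{eq:moments},
\[
 \sum_i\Q(x_jN_i)=\E[|\nabla x_j|^2-x_j^2]=-aM_j,\qquad
 \Q(x_jN_j,1)=-(2M_j-aG_j).
\]
Stability therefore gives
\[
 0\le\sum_i\Q(x_jN_i-\delta_{ij}M_j)
 =-aM_j+2M_j(2M_j-aG_j)-M_j^2(1+\E|A|^2).
\]
Divide by $M_j$ and sum over $j$. Since $\sum_jG_j=1$ and
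$\sum_jM_j=\bar h:=\E h$,
\begin{equation}\label{eq:rank1}
 a(k+2)\le(3-\E|A|^2)\,\bar h\le g(\bar h),\qquad
 g(y):=3y-\frac{y(y-a)^2}{k-1}.
\end{equation}
Here we used $\E|A|^2\ge(\E H)^2/(k-1)$.

Let $r$ be the positive root of $r(r-a)=k-1$. Summing the first identity in
\eqref{eq:moments} gives $\bar h^2\le\E|x|^2=k-1+a\bar h$. Together with $H\ge0$
this shows $a\le\bar h\le r$. On $[a,r]$ we have $(y-a)^2\le y(y-a)\le k-1$, so
$g'\ge0$ there. Thus \eqref{eq:rank1} yields $a(k+2)\le g(r)=2r+a$, that is,
$r\ge a(k+1)/2$. Consequently $k-1=r(r-a)\ge a^2(k+1)(k-1)/4$.
\end{proof}

We can now supply the step which was postponed in
Proposition~\ref{prop:structure}.

\begin{lemma}\label{lem:finish}
For $v\in(\frac12,1)$, the sequence $I_n(v)$ is eventually constant.
\end{lemma}

\begin{proof}
For large $n$, Proposition~\ref{prop:gain} shows that an extended minimizer is
independent of $z$. By Proposition~\ref{prop:convex} it is a cylinder over a
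bounded symmetric convex set $K\subset\R^k$, which is a minimizer for $I_k(v)$
and hence stable. By \eqref{eq:abounds} and Proposition~\ref{prop:rank},
$k\le k_0:=\lceil4(v-\frac12)^{-2}\rceil$. Thus $I_n(v)=I_{k_0}(v)$ for all
large $n$.
\end{proof}

\section{The Key Inequality}\label{sec:key}

To obtain $k\le2$ from Proposition~\ref{prop:rank} we need $a>1$. This will come
from the following dimension-free inequality, which assumes neither symmetry nor
stability.

\begin{proposition}[Key Inequality]\label{prop:key}
Let $k\ge2$, and let $K\subset\R^k$ be a bounded convex open set with smooth
boundary and $0\in K$. If $H=h-a$ on $\partial K$ with $a\le1$, then
\[
 \gamma_k(K)<1.814\,P_{\gamma_k}(K).
\]
\end{proposition}

For the ball $B_2^3$, which has $a=1$, the ratio is about $1.71$.

\begin{proof}
\noindent\emph{Step 1. A monotonicity formula along dilations.}
For $t\in(0,1]$ let $\dd\mu_t=t^{k-1}\rho_k(tx)\dd\mathcal H^{k-1}$ on
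$\partial K$. The map $(t,x)\mapsto tx$ has Jacobian $t^{k-1}h>0$, so
\begin{equation}\label{eq:volume}
 \gamma_k(K)=\int_0^1\int h\dd\mu_t\dd t.
\end{equation}
Let $\psi(h,t)\ge0$ be $C^1$ and nonincreasing in $h$. Let $x^T$ be the tangential
part of $x$, so that $\nabla h=Ax^T$ and $\operatorname{div}x^T=k-1-Hh$. The
divergence theorem for the field $\psi\rho_k(tx)x^T$ on $\partial K$ gives
\[
 \int\psi\,(k-1-t^2|x|^2)\dd\mu_t
 =\int\bigl[\psi\,(Hh-t^2h^2)-\psi_h\,A(x^T,x^T)\bigr]\dd\mu_t.
\]
(For constant $\psi$ and $a=0$, this is the computation by which the entropy of a
self-shrinker is identified in \cite{CM}.) By convexity
$-\psi_hA(x^T,x^T)\ge0$, and $H\ge h-1$. Therefore
\[
 \frac d{dt}\int\psi\dd\mu_t\ge
 \int\Bigl[\psi_t+\frac{(1-t^2)h^2-h}t\,\psi\Bigr]\dd\mu_t.
\]
Suppose that $\psi$ satisfies
\begin{equation}\label{eq:super}
 \psi_t+\frac{(1-t^2)h^2-h}t\,\psi\ge h\qquad(h>0,\ 0<t<1).
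\end{equation}
Then integration in $t$ and \eqref{eq:volume} give
$\gamma_k(K)\le\int\psi(h,1)\dd\mu_1$.

\medskip\noindent\emph{Step 2. A solution of \eqref{eq:super}.}
Define
\[
 b(\sigma)=\begin{cases}0,&0\le\sigma\le\frac12,\\
 \frac3{16}(2\sigma-1),&\frac12\le\sigma\le1,\\ \frac3{16},&\sigma\ge1,\end{cases}
 \qquad q(\sigma)=2\sigma-1-b(\sigma),
\]
\[
 \Theta(\sigma)=\int_0^\infty\exp\Bigl(-\int_\sigma^{\sigma+y}q\Bigr)\dd y.
\]
Then $\Theta'=q\Theta-1$, and $\Theta$ is decreasing because $q$ is increasing.
Guided by the Wilson--Hilferty cube-root transformation of the $\chi^2$
distribution \cite{WH}, set
\[
 \xi=1-t^{2/3},\qquad\sigma=\tfrac32\xi h,\qquad
 \psi(h,t)=t^{1/3}\Theta(\sigma).
\]
This function is nonincreasing in $h$, and $\psi(h,1)=\Theta(0)$. We have
\[
 \psi_t=\frac{\Theta}{3(1-\xi)}+h-hq\Theta,\qquad
 1-t^2=3\xi(1-\xi)+\xi^3.
\]
Hence the left side of \eqref{eq:super} minus $h$ equals
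\[
 \frac\Theta{1-\xi}\Bigl[\tfrac13+\xi^3h^2-\xi h+(1-\xi)hb\Bigr]
 =\frac\Theta{3\xi(1-\xi)}
 \Bigl[\tfrac43\sigma^2\xi^2-(2\sigma-1+2\sigma b)\xi+2\sigma b\Bigr].
\]
The last bracket is clearly nonnegative when $\sigma\le\frac12$. For
$\sigma>\frac12$ it suffices that its discriminant in $\xi$ be nonpositive:
\[
 (2\sigma-1+2\sigma b)^2\le\tfrac{32}3\sigma^3b.
\]
On $(\frac12,1]$ this amounts to $110\sigma^3-87\sigma^2-80\sigma+64\ge0$. This
cubic is convex there. At $\sigma=0.82$ its value exceeds $0.55$ and its slope
has modulus less than $0.8$, so its tangent line at that point is positive on the
whole interval. On $[1,\infty)$ the condition is
$128\sigma^3-361\sigma^2+304\sigma-64\ge0$. This cubic is convex there, with
value $\frac{31}{16}$ and slope $\frac32$ at $\sigma=\frac54$, and again the
tangent line is positive. This proves \eqref{eq:super}.

\medskip\noindent\emph{Step 3. The constant.}
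By the first two steps, $\gamma_k(K)\le\Theta(0)P_{\gamma_k}(K)$. Shifting the
variable by $\frac12$ and completing the square in the last range,
\[
 \Theta(0)=e^{1/4}\Bigl[\int_0^{1/2}e^{-y^2}\dd y
 +\int_0^{1/2}e^{-13y^2/16}\dd y
 +e^{-39/1024}\Bigl(\frac{\sqrt\pi}2-\int_0^{13/32}e^{-y^2}\dd y\Bigr)\Bigr].
\]
The alternating Taylor series show that the three terms in brackets are less than
$0.4613$, $0.4682$ and $0.4826$. Since $e^{1/4}<1.2841$, we get
$\Theta(0)<1.814$.
\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:main2} and \ref{thm:main3}}
\label{sec:proofs}

Let $J(v)=2\varphi(r)$, with $r=\Phi^{-1}(\frac{1+v}2)$, be the perimeter of the
slab of volume $v$. Then $J'(v)=-r$, so $J$ is decreasing and concave. At
$v=\frac34$ we have $r=1.1503\ldots$ and $0.4117<J(\frac34)<0.412$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By complementation we may assume $v\ge\frac34$. By
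Proposition~\ref{prop:structure}, $I_\infty(v)$ is attained in some dimension.
Every set which attains it is a cylinder over a stable convex set
$K\subset\R^k$ satisfying \eqref{eq:K} with $a>0$. We claim that $k=1$.

Suppose $k\ge2$. Since $P_{\gamma_k}(K)\le J(v)\le J(\frac34)$,
\[
 \frac{\gamma_k(K)}{P_{\gamma_k}(K)}>\frac{0.75}{0.412}>1.82.
\]
The Key Inequality forces $a>1$. Proposition~\ref{prop:rank} then gives $k=2$ and
$a\le2/\sqrt3$. Now $K$ is a bounded minimizer for $I_2(v)$. By Milman's theorem,
that is, Conjecture~\ref{conj} for $n=2$, it is a disk $B_r^2$.

As $a=r-1/r$, we have $r^2\le3$. Hence $u=1-v=e^{-r^2/2}$ lies in $[0.22,0.25]$.
The perimeter of the disk is $u\sqrt{2\log(1/u)}$, a concave function of $u$. It
exceeds $0.382$ at $u=0.22$ and $0.416$ at $u=0.25$. By concavity of $J$, on the
same interval
\[
 J(1-u)\le0.412-1.15\,(0.25-u),
\]
and the right side equals $0.3775$ and $0.412$ at the two endpoints. So the disk
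has larger perimeter than the slab, a contradiction.

Thus $I_\infty(v)=J(v)$, and only slabs attain this value. Since
$I_\infty\le I_n\le J$, the same is true of $I_n(v)$ for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main3}]
The function $\tI=\inf_n\tI_n$ is concave on $(0,1)$ and symmetric about
$\frac12$. It satisfies $\tI\le I_n$ for all $n$, and equals $I_\infty$ on
$(\frac12,1)$. Fix $v>\frac12$, put $\tau=\Phi^{-1}(v)$, and let $K$ be as in
Proposition~\ref{prop:structure}, with perimeter $P=\tI(v)$.

Let $W(s)$ be the Gaussian volume of the parallel set of $K$ at small signed
distance $s$. Then $W'(s)$ is the perimeter of that set, $W'(0)=P$, and
$W''(0)=-aP$ by \eqref{eq:K}. Using the parallel sets as competitors shows that
$\tI'(v)=-a$ whenever the derivative exists. Ehrhard's inequality for convex sets
\cite{Ehrhard} states that $\Phi^{-1}(W(s))$ is concave for $s\ge0$. Its second
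derivative at $0$ gives
\begin{equation}\label{eq:ehrhard}
 a\ge\tau\,\frac{\tI(v)}{I_\gamma(v)}.
\end{equation}
Since $I_\gamma'(v)=-\tau$, this says that $(\tI/I_\gamma)'\le0$ almost everywhere.
So $\tI/I_\gamma$ is nonincreasing on $[\frac12,1)$. By Theorem~\ref{thm:main} and
symmetry, for $v\in[\frac14,\frac34]$,
\begin{equation}\label{eq:ratio}
 \frac{\tI(v)}{I_\gamma(v)}\ge\frac{J(3/4)}{I_\gamma(3/4)}
 >\frac{0.4117}{0.3178}>1.295.\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
For $v\ge\frac34$ this follows from Theorem~\ref{thm:main}. Let
$\frac12<v<\frac34$, and consider any set attaining $I_\infty(v)$, with $K$ and
$k$ as in Proposition~\ref{prop:structure}. By \eqref{eq:ehrhard} and
\eqref{eq:ratio}, $a\ge1.295\,\tau$. By Proposition~\ref{prop:rank}, either $k=1$
or $k+1\le4/a^2<\frac52\tau^{-2}$. In both cases $k\le k_v$. It follows that
$I_n(v)=I_\infty(v)$ for all $n\ge k_v$. Every minimizer in such a dimension
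attains $I_\infty(v)$, and hence has the stated form.
\end{proof}

\subsection{A conditional complement}\label{sec:conditional}
Corollary~1.3 of Viana \cite{Viana} asserts the following.
\begin{quote}
(V)\quad Among antipodally symmetric subsets of a round sphere with prescribed
volume, the least perimeter is attained by a set $\{x_1^2+\cdots+x_j^2<c\}$.
\end{quote}

\begin{remark}
We have kept the main theorems independent of (V) because we could not verify one
step of its proof in the arXiv version, which is the one we consulted. The step is
the case $\beta_0=0$ of the lemma stating that critical points of the auxiliary
functional $F(\varphi,a,\beta)$ give test fields of mean zero. At $\beta_0=0$,
criticality appears to give the vanishing of only one component of the mean.
\end{remark}

\begin{proposition}
Assume \textup{(V)}. Then for every $v\in(\frac12,1)$ and $n\ge k_v$, the value
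$I_n(v)$ is attained by a round cylinder.
\end{proposition}

\begin{proof}
Let $K\subset\R^k$ attain $I_\infty(v)$. On the sphere of radius $\sqrt m$ in
$\R^m$, with normalized measure, consider $\{(x_1,\ldots,x_k)\in t_mK\}$, where
$t_m\to1$ is chosen so that the measure is $v$. Its perimeter tends to
$I_\infty(v)$ as $m\to\infty$. By (V) there are tubes of no larger perimeter.
After complementation they have $j=j_m\le m/2$ and measure $v$ or $1-v$.

The perimeter of a tube is the density, at the corresponding quantile, of the
distance $\sqrt m\,\theta$ to its core. This density is log-concave and
proportional to $\sin^{j-1}\theta\cos^{m-j-1}\theta$. Suppose $j_m\to\infty$. Then
the second derivative of its logarithm tends to $-2$ at bounded distance from the
mode, so the perimeters tend to $\sqrt2I_\gamma(v)$. This is impossible: by
Proposition~\ref{prop:structure} the half-space $\{z<c\}$ is not an extended
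minimizer in high dimension, so $I_\infty(v)<\sqrt2I_\gamma(v)$.

Hence $j_m=j$ along a subsequence, and the densities converge to the $\chi_j$
density. Thus a ball in $\R^j$, or its complement, attains $I_\infty(v)$. By
Theorem~\ref{thm:main2} it is a ball, and $j\le k_v$.
\end{proof}

\appendix
\section{Regularity and the curvature identities}

\subsection{Proof of Lemma~\ref{lem:reg}}
By Lemma~\ref{lem:sym}, $E$ is minimizing among all even sets of its measure. Away
from the axis $\{x=0\}$, a modification in a small ball can be repeated in the
reflected ball. So there $E$ is a local minimizer of a smoothly weighted perimeter
under a volume constraint. By the regularity theory for such sets
\cite{Morgan,Maggi}, its boundary is smooth off a relatively closed set of
Hausdorff dimension at most $n-7$. Let $\Sing$ be the union of this set with the
part of $\partial E$ on the axis. The axis has dimension $1\le n-7$, which proves
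(i). Part (ii) consists of the first and second variation formulas, applied to
even normal variations with compact support.

For (iii), remove from $E$ a small ball $B_r(X)$ and its reflection. Restore the
lost measure, which is $O(r^{n+1})$, by an even variation near regular points away
from these balls. Minimality gives $\mu(\Sigma\cap B_r(X))\le Cr^n$ for small $r$,
locally uniformly in $X$, including on the axis.

Given $R$, cover $\Sing\cap\overline B_{R+1}$ by finitely many small balls
$B_{r_i}$ centered on $\Sing$, with $\sum r_i^{n-6}$ as small as we wish. For each
of them take a cutoff which vanishes on $B_{r_i}$, equals $1$ off $B_{2r_i}$, and
has gradient at most $1/r_i$. Take also a $1$-Lipschitz radial cutoff which equals
$1$ on $B_R$ and vanishes off $B_{R+1}$. Let $\eta$ be the minimum of all these
functions and their reflections. Then
\[
 \int|\nabla\eta|^6\le C_R\sum r_i^{n-6}+\mu(\Sigma\setminus B_R).
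\]
Letting $R\to\infty$, with the cover chosen after $R$, gives the sequence $\eta_j$.
Cutoffs of this kind are classical; compare \cite{MorganRitore}.

\subsection{Proof of \eqref{eq:identities}}
The first identity follows from $\Delta X=-HN$ and \eqref{eq:stat}. Differentiating
\eqref{eq:stat} gives
\[
 \nabla H=A(DX)^T+(DN)^T,
\]
where $T$ denotes the tangential part. Together with $\Delta N=\nabla H-|A|^2N$,
this gives $\Lap N=(DN)^T-|A|^2N$, which is the second identity. Differentiating
once more and using the Codazzi equation,
\[
 \nabla^2H=\nabla_{(DX)^T}A+AD_T+D_TA-\ip{DX}NA^2-\ip{DN}NA.
\]
Substituting this in Simons' identity $\Delta A=\nabla^2H+HA^2-|A|^2A$ gives the
third.

\end{document}
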